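\documentclass{amsart}
\usepackage[all]{xy}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\WW}{\mathbb W}
\newcommand{\OO}{\mathcal O}
\newcommand{\tK}{\widetilde K}
\newcommand{\Kn}{K^{\mathrm{nil}}}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Aut}{Aut}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}

\begin{document}

\title[Higher $K$-theory of groups of prime order]
{Higher algebraic $K$-theory of groups of prime order and of certain reflection groups.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute $K_n(\Z C_p)$, for every prime $p$ and every $n\geq 2$, in terms of the $K$-theory of $\Z$ and $\Z[\zeta_p]$. In even degrees a group of big Witt vectors splits off. Its length is $n/2$ for $n>2p$ and $n/2-1$ for $n\leq 2p$. Above an explicit degree, the splitting extends to all groups of square-free order. We deduce the higher $K$-theory of all Coxeter groups whose finite labels are odd primes, among them the reflection group of the regular ideal tetrahedron in $\mathbb H^3$.
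\end{abstract}

\maketitle

\section{Introduction}

This paper computes all the higher algebraic $K$-groups of the integral group ring of a group of prime order. It then does the same for a family of reflection groups which includes one of the hyperbolic 3-simplex groups.

Lafont and Ortiz \cite{LO} calculated $K_n(\Z\Gamma)$ for $n\leq 1$, up to two Nil-groups, for the 32 hyperbolic 3-simplex reflection groups; see \cite{LMO} for other polyhedra. Their method reduces the problem to finite and virtually cyclic subgroups, and this reduction is now valid in all degrees \cite{Weg}. The obstacle in higher degrees is the input. For $G$ finite, the groups $K_n(\Z G)$ are finitely generated of known rank \cite{Ku}, and the Nil-groups have finite exponent \cite{CPT}. But as far as we know, there is no non-trivial finite group $G$ for which $K_n(\Z G)$ has been determined for all $n$.

Let $p$ be a prime, $\zeta$ a primitive $p$-th root of unity, and $\pi=1-\zeta$. We write $K(R,I)$ for the fiber of $K(R)\to K(R/I)$, and $\tK(RG)$ for the fiber of the augmentation, so that $K_n(RG)=K_n(R)\oplus \tK_n(RG)$. For an $\F_p$-algebra $k$, the group of big Witt vectors of length $r$ is
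\begin{equation}\label{witt}
\WW_r(k)=\bigoplus_{1\leq m\leq r,\; p\nmid m} W_{s(m,r)}(k),
\qquad s(m,r)=\#\{i\geq 0 : mp^i\leq r\}.
\end{equation}
Since $W_s(\F_p)=\Z/p^s$, the group $\WW_r(\F_p)$ has order $p^r$. Finally, put
$$r_p=\begin{cases} r-1 & \text{if } r\leq p,\\ r & \text{if } r>p.\end{cases}$$

\begin{main}\label{A}
Let $p$ be any prime and let $r\geq 1$.
\begin{enumerate}
\item There is an isomorphism $\tK_{2r}(\Z C_p)\cong K_{2r}(\Z[\zeta],\pi)\oplus \WW_{r_p}(\F_p)$.
\item The natural map $\tK_{2r+1}(\Z C_p)\to K_{2r+1}(\Z[\zeta],\pi)$ is injective, and it is bijective if $r>p$. If $r\leq p$, its image has index $p$ and is the kernel of the valuation $v_r$ defined in Section 3.
\end{enumerate}
\end{main}

The groups $K_n(\Z[\zeta],\pi)$ are invariants of a number ring. They differ from $K_n(\Z[\zeta])$ only through the cyclic groups $K_*(\F_p)$, whose orders are prime to $p$. After inverting $p$, Theorem \ref{A} reduces to classical excision \cite{W81}, so its content is at the prime $p$. The case $r=1$ belongs to the classical theory of $K_2$; see for instance \cite{Ol}.

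For other finite groups the number-theoretic part is homotopy $K$-theory $KH(\Z G)$. It is a homotopy pullback of the $K$-theories of a maximal order and of two finite semisimple rings \cite{W89}. Suppose that $G$ has a Sylow subgroup $P$ of order $p$. Let $N$ be its normalizer and $P\times C$ its centralizer. For $c\in C$, let $e(c)$ be the order of the image of the centralizer $C_N(c)$ in $\Aut(P)$. Put
$$\WW_r(G,p)=\bigoplus_{(c)}\WW_{\lfloor r/e(c)\rfloor}(\F_p),$$
where the sum is over the $N$-conjugacy classes of elements of $C$.

\begin{main}\label{B}
Let $G$ be a finite group with a Sylow subgroup of order $p$, and let $r\geq 1$. After localizing at $p$ there is an exact sequence
$$0\to K_{2r+1}(\Z G)\to KH_{2r+1}(\Z G)\xrightarrow{\partial} \WW_r(G,p)\xrightarrow{\iota} K_{2r}(\Z G)\to KH_{2r}(\Z G)\to 0,$$
and $\iota$ is split injective if $r>p$. In particular, if $|G|$ is square-free and $r$ exceeds all its prime factors, then $K_{2r+1}(\Z G)\cong KH_{2r+1}(\Z G)$ and
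$$K_{2r}(\Z G)\cong KH_{2r}(\Z G)\oplus \bigoplus_{p\mid |G|}\WW_r(G,p).$$
\end{main}

For $r\leq p$ we describe the kernel of $\partial$ in Section 5, but for general $G$ we do not solve the extension problem in this range.

Now let $\Gamma$ be a finitely generated Coxeter group in which each $m_{ij}$, $i\neq j$, is an odd prime or $\infty$. Let $\mathcal G$ be the graph on the generators having an edge $e$, labelled $m_e$, for each finite $m_{ij}$. Let $b_0,b_1$ be its Betti numbers. For an odd prime $q$, let $\mathfrak q$ be the prime above $q$ in $R_q=\Z[\zeta_q+\zeta_q^{-1}]$, and put
$$Y_{2r}(q)=K_{2r}(R_q,\mathfrak q)\oplus \WW_{\lfloor r_q/2\rfloor}(\F_q),\qquad Y_{2r+1}(q)=K_{2r+1}(R_q,\mathfrak q).$$

\begin{main}\label{C}
For such a group $\Gamma$ and every $n\geq 2$,
$$K_n(\Z\Gamma)\cong K_n(\Z)\oplus \tK_n(\Z C_2)^{b_0}\oplus \tK_{n-1}(\Z C_2)^{b_1}\oplus\bigoplus_e Y_n(m_e)\oplus \mathcal N_n .$$
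Here $\mathcal N_n=0$ if $b_1=0$. Otherwise $\mathcal N_n$ is a countably infinite sum of copies of $\bigoplus_{2\leq 2^j\leq n}\Z/2^j$.
\end{main}

For the regular ideal tetrahedron, $\mathcal G$ is the complete graph on four vertices with all labels $3$. The other 31 simplex groups contain subgroups of order $4$, and we do not compute their higher $K$-theory.

Here are the main steps. Land--Tamme \cite{LT23} and, independently, Krause--Nikolaus identified the ring spectrum which measures the failure of excision for the Rim square. Bay\i nd\i r--Moulinos \cite{BM} computed its $K$-theory. As Land and Tamme point out, these results bear on $K(\Z C_p)$. They give at once an exact sequence
\begin{multline}\label{five}
0\to \tK_{2r+1}(\Z C_p)\to K_{2r+1}(\Z[\zeta],\pi)\xrightarrow{\ \partial_r\ }\WW_r(\F_p)\\
\to \tK_{2r}(\Z C_p)\to K_{2r}(\Z[\zeta],\pi)\to 0,
\end{multline}
which we recall in Section 2. It remains to:
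\begin{enumerate}
\item determine $\partial_r$ for all $r$ (Section 3),
\item solve the extension problem (Section 4), and
\item pass to other finite groups (Section 5) and to reflection groups (Section 6).
\end{enumerate}

For the first two steps we work over $W(\overline\F_p)$. There the even $p$-adic $K$-groups of the cyclotomic ring vanish, which will split the extension. Moreover, modulo any power of $p$, every class of degree $2r+1$ is a transfer of an $r$-th power of a Bott element times an element of $K_1$. Such transfers go back to Soul\'e \cite{So}. The target of $\partial_r$ is the homotopy of an Eilenberg--Mac\,Lane spectrum, and in homology the Bott element has divided powers. So the values of $\partial_r$ are divisible by $r!$, which forces $\partial_r=0$ for $r\geq 2p$. Smaller $r$ are handled with products and the trace to $\THH$. Explicit groups are listed in Tables 1 and 2 of the Appendix.

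\section{The Rim square}

Fix a prime $p$ and write $P=C_p=\langle g\rangle$. The group $\Delta=\Aut(P)=\F_p^\times$ acts on $\Z P$ and on its quotient $\Z[\zeta]$. Every $\Z_p[\Delta]$-module is the sum of its eigenspaces for the powers of the Teichm\"uller character $\omega$.

Let $D=\tau_{\geq 0}\Z^{tP}$ be the connective Tate cohomology ring spectrum. Then $\pi_*D=\F_p[t]$ with $|t|=2$, and $\Delta$ acts on $\pi_2D=H_1(P)$ by $\omega$.

\begin{theorem}[Land--Tamme, Krause--Nikolaus; see {\cite[Introduction]{LT23}}]\label{LT}
There is a commutative square of $\Z$-algebras
$$\xymatrix{\Z P\ar[r]\ar[d] & \Z[\zeta]\ar[d]\\ \Z\ar[r] & D}$$
which is the Rim square on $\pi_0$, and which every localizing invariant of $\Z$-linear categories sends to a homotopy pullback.
\end{theorem}

We need this square to be $\Delta$-equivariant, so we indicate why it is. Land and Tamme consider the category of triples $(X,Y,f)$, where $X$ is a perfect $\Z$-module, $Y$ is a perfect $\Z[\zeta]$-module, and $f\colon X\to Y/\pi$. The object $U=(\Z,\Z[\zeta],1)$ has endomorphism ring $\Z P$. The fourth corner of their square is the endomorphism ring of $T=(0,\Z[\zeta],0)$ in the Verdier quotient by $U$, and this construction is functorial.

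The functor $\map(U,-)$ sends $T$ to the augmentation ideal $I$. So it maps the fourth corner equivariantly to the endomorphism ring of $I\simeq\Sigma^{-1}\Z$ in $D^b(\Z P)/\mathrm{Perf}(\Z P)$, which is $\Z^{tP}$. In both quotient categories the endomorphism spectrum is the cofiber of a composition map
$$\map(U,T)\otimes_{\Z P}\map(T,U)\to \map(T,T).$$
The functor preserves $\map(U,T)=I$ and $\map(T,U)=\Z[\zeta]=\mathrm{RHom}(I,\Z P)$. It identifies $\map(T,T)=\Z[\zeta]$ with the connective cover of $\mathrm{RHom}(I,I)$. Hence our equivariant map is a connective cover.

For an $\F_p$-algebra $k$, we write $k[t]$ for the graded polynomial ring with $|t|=2$, regarded as a ring spectrum. We let $\Delta$ act on $t$ by $\omega$.

\begin{lemma}\label{formal}
Let $R$ be $\Z$, a polynomial ring $\Z[u]$, or a group ring $W(k)C$ with $k$ a perfect field of characteristic $p$. There is a $\Delta$-equivariant equivalence of ring spectra $R\otimes_\Z D\simeq (R/p)[t]$. It is natural in $k$ and $C$, and compatible with $\Z\to R$.
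\end{lemma}

\begin{proof}
The commutative ring spectrum $D^{h\Delta}$ has $\pi_0=\F_p$. By the Hopkins--Mahowald theorem \cite[Theorem 4.18]{MNN} it receives an $E_2$-map from $H\F_p$. So $D$ is an $\F_p$-algebra on which $\Delta$ acts linearly. As $|\Delta|$ is prime to $p$, the line $\pi_2D$ splits off equivariantly. The free algebra on this line maps to $D$ by an equivalence, which settles the case $R=\Z$.

Each of the other rings is $p$-adically equivalent to $S\wedge H\Z$, where $S$ is $\mathbb S[u]$ or the group ring of $C$ over the spherical Witt vectors of $k$. Therefore $R\otimes_\Z D\simeq S\wedge D\simeq S\wedge\F_p[t]\simeq (R/p)[t]$.
\end{proof}

Without the group action, the equivalence $D\simeq \F_p[t]$ appears in \cite{LT23}. It is not $\Z$-linear, and this is why $\partial_r$ can be non-zero.

\begin{theorem}[Bay\i nd\i r--Moulinos {\cite[Theorem 1.2]{BM}}]\label{BM}
Let $k$ be a perfect field of characteristic $p$. Then $K_*(k[t],t)$ vanishes in even degrees, and $K_{2r+1}(k[t],t)\cong\WW_r(k)$.
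\end{theorem}

We shall use that this isomorphism is natural in $k$, and that \emph{$\Delta$ acts on the $m$-th summand of \eqref{witt} by $\omega^m$}. Both facts can be read off from the proof. Additively,
\begin{equation}\label{thh}
\THH_*(k[t])=k[\sigma]\otimes k[t]\otimes\Lambda(dt),\qquad |\sigma|=2,\quad |dt|=3.
\end{equation}
The spectrum $\THH(k[t])$ splits by weight, with $t$ and $dt$ of weight one. The $m$-th summand of \eqref{witt} is the contribution of the weights $m,mp,mp^2,\dots$ to topological cyclic homology. With $s=s(m,r)$, it projects isomorphically onto $\pi_{2r+1}$ of the homotopy $S^1$-fixed points in weight $mp^{s-1}$. This is a free $W_s(k)$-module on a generator defined over $\F_p$. The group $\Delta$ acts by $\omega^n$ on the homotopy of the piece of weight $n$, hence on that of its homotopy fixed points, and $\omega^{mp^i}=\omega^m$.

Apply the invariant $K(R\otimes -)$ to Theorem \ref{LT}. For $R$ as in Lemma \ref{formal}, we obtain natural $\Delta$-equivariant fiber sequences
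\begin{align}
\tK(RP)&\to K(R[\zeta])\to K((R/p)[t]), \label{fib1}\\
\tK(RP)&\to K(R[\zeta],\pi)\to K((R/p)[t],t). \label{fib2}
\end{align}
For $R=\Z$, the second one gives \eqref{five}.

\section{The boundary map over $W(\overline\F_p)$}

From now on we put
$$k=\overline\F_p,\qquad W=W(k),\qquad A=WP,\qquad \OO=W[\zeta],\qquad F=\OO[1/p].$$
\emph{In this section all spectra are $p$-completed.} We use the following known results.

\begin{itemize}
\item By Quillen's computation, $K(\F_p)=K(k)=H\Z_p$. So there is a fiber sequence $K(\OO)\to K(F)\to\Sigma H\Z_p$. In particular $K_n(\OO)=K_n(F)$ for $n\geq 2$, also with finite coefficients.

\item Every finite extension $L$ of $F$ has cohomological dimension one, and the norm $L^\times\to F^\times$ is onto \cite[X, \S 7]{Se}. The motivic spectral sequence and the norm residue theorem \cite[VI.4]{W13} give, for $r\geq 0$, natural isomorphisms
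$$K_{2r}(L;\Z/p^s)\cong H^0(L,\mu_{p^s}^{\otimes r}),\qquad K_{2r+1}(L;\Z/p^s)\cong H^1(L,\mu_{p^s}^{\otimes (r+1)}),$$
compatible with products. Hence $K_{2r}(L)=0$ for $r\geq 1$, and $K_{2r+1}(L;\Z/p^s)=K_{2r+1}(L)/p^s$ for $r\geq 0$. If the Galois module $\mu_{p^s}^{\otimes a}$ is trivial over $L$, then multiplication by a generator of $K_{2a}(L;\Z/p^s)\cong\Z/p^s$ is an isomorphism
\begin{equation}\label{bott}
K_{2j+1}(L)/p^s\xrightarrow{\ \cong\ }K_{2(j+a)+1}(L)/p^s\qquad (j\geq 0).
\end{equation}
This uses only the product of a $p$-adic class with a mod $p^s$ class, so it is valid for $p^s=2$ as well.

\item By B\"okstedt, the first non-zero homotopy group of $\THH(\Z)$ in positive degrees is $\THH_{2p-1}(\Z)=\Z/p$. There is a class $\lambda\in K_{2p-1}(\Z)$ whose trace $\bar\lambda$ generates it; see \cite{Ro}.
\end{itemize}

Let $\beta\in\tK_2(\Z P;\Z/p)$ be the Bott element. It comes from $\pi_2(BP;\Z/p)$, its Bockstein is $[g]$, and it maps to a generator of $K_2(F;\Z/p)$. For $r\geq 0$ we define the \emph{valuation}
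$$v_r\colon K_{2r+1}(F)\to H^1(F,\mu_p^{\otimes (r+1)})=F^\times\otimes\mu_p^{\otimes r}\xrightarrow{\ \mathrm{ord}\otimes 1\ }\mu_p^{\otimes r},$$
where $\mu_p^{\otimes 0}=\Z/p$. It is an equivariant surjection onto a group of order $p$, on which $\Delta$ acts by $\omega^r$. For $L=F$, the isomorphisms \eqref{bott} carry $\ker v_j$ onto $\ker v_{j+a}$.

By \eqref{fib1} and Theorem \ref{BM}, for $r\geq 1$ there is an exact sequence
\begin{equation}\label{loc}
0\to\tK_{2r+1}(A)\to K_{2r+1}(\OO)\xrightarrow{\ \partial_r\ }\WW_r(k)\to\tK_{2r}(A)\to 0.
\end{equation}

\begin{proposition}\label{key}
If $r>p$, then $\partial_r=0$. If $1\leq r\leq p$, then $\ker\partial_r=\ker v_r$. In this case the image $Z_r$ of $\partial_r$ lies in $\WW_r(\F_p)$, and $\WW_r(\F_p)/Z_r\cong\WW_{r-1}(\F_p)$ as $\Delta$-modules.
\end{proposition}

\begin{proof}
The spectrum $\tK(A)$ is a $K(A)$-module, and $K_{2r+1}(k[t];\Z/p^s)=\WW_r(k)/p^s$. So \eqref{fib1} gives the following observation.

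\smallskip
\noindent $(*)$ \emph{Let $b\in\tK_{2a}(A;\Z/p^s)$ and $y\in K_{2j+1}(A)$, and put $r=a+j$. If $x\in K_{2r+1}(\OO)$ reduces mod $p^s$ to the image of $by$, then $\partial_r x\in p^s\WW_r(k)$.}

\vskip 5pt
\noindent{\bf Claim 1:} $\partial_{p-1}(\lambda)\neq 0$.
\vskip 5pt

The class $\partial_{p-1}(\lambda)$ is the image of $\lambda$ under the unit $\Z\to W\otimes D$. The trace is natural, and $\THH_*(D)$ injects into $\THH_*(W\otimes D)$ by \eqref{thh}. So it suffices to show that $\bar\lambda$ is non-zero in $\THH_{2p-1}(D)$.

Hochschild homology over $\Z$ is given by $\HH(D)=\THH(D)\wedge_{\THH(\Z)}H\Z$. The fiber of $\THH(D)\to\HH(D)$ is therefore $\THH(D)\wedge_{\THH(\Z)}\tau_{\geq 1}\THH(\Z)$. Its homotopy starts in degree $2p-1$, where it is generated by $\bar\lambda$. Thus
$$\HH_{2p-1}(D)=\THH_{2p-1}(D)/\langle\bar\lambda\rangle.$$
By \eqref{thh}, the group $\THH_{2p-1}(D)$ has order $p^{p-1}$. On the other hand, Theorem \ref{LT} gives an exact sequence
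$$\HH_{2p-1}(\Z[\zeta])\to\HH_{2p-1}(D)\to\HH_{2p-2}(\Z P).$$
The right-hand group is $\Z P\otimes H_{2p-2}(P;\Z)=0$. The left-hand group is $\Z[\zeta]/\Phi_p'(\zeta)$, where $\Phi_p$ is the cyclotomic polynomial, and it has order $p^{p-2}$. So $\HH_{2p-1}(D)$ is a proper quotient of $\THH_{2p-1}(D)$, and $\bar\lambda\neq 0$.

\vskip 5pt
\noindent{\bf Claim 2:} Let $U_r$ be the image of $\tK_{2r+1}(A)$ in $K_{2r+1}(F)/p$. For $0\leq r\leq p-1$, the group $U_r$ is the kernel of $v_r$ on $K_{2r+1}(F)/p$. For $1\leq r\leq p-1$, we have $\ker\partial_r=\ker v_r$.
\vskip 5pt

The augmentation ideal of $A$ maps isomorphically onto $\pi\OO$, and $k^\times$ is $p$-divisible. Hence $U_0=\ker v_0$.

Let $1\leq r\leq p-1$. Then $p$ kills $\WW_r(k)$. So $\partial_r$ factors through $K_{2r+1}(F)/p$, where its kernel is $U_r$. By $(*)$ we have $\beta U_{r-1}\subset U_r$. It follows inductively from \eqref{bott} that $\ker v_r\subset U_r$.

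Suppose that one of these inclusions were strict. Since $\ker v_r$ has index $p$, the group $U_r$ would be all of $K_{2r+1}(F)/p$. Multiplying by $\beta$, we would find that $U_{p-1}$ is all of $K_{2p-1}(F)/p$. This contradicts Claim 1.

\vskip 5pt
\noindent{\bf Claim 3:} For every $r\geq 1$, the image of $\partial_r$ lies in $r!\,\WW_r(k)$. In particular $\partial_r=0$ for $r\geq 2p$.
\vskip 5pt

Choose $s\geq 4$ such that $p^s$ kills $\WW_r(k)$. Then homotopy with coefficients $\Z/p^s$ has its usual products. Let $\mu=\mu_{p^s}$ and $L=F(\mu)$, and let $\phi\colon\Sigma^\infty B\mu_+\to K(L)$ be the canonical ring map. Let $\gamma\in\pi_2^{\mathrm{st}}(B\mu;\Z/p^s)$ be a Bott element. Its $r$-th power $\gamma^r$ lies in the reduced part $\pi^{\mathrm{st}}_{2r}(B\mu;\Z/p^s)$, and $\phi(\gamma^r)$ generates $K_{2r}(L;\Z/p^s)$.

The transfer $\mathrm{tr}\colon K_{2j+1}(L)/p\to K_{2j+1}(F)/p$ is onto for $j=0$, and it commutes with multiplication by $\beta$. By \eqref{bott} it is onto for all $j$. Consequently the transfer is also onto mod $p^s$. Now apply \eqref{bott} over $L$. We see that for each $x\in K_{2r+1}(\OO)$ there is a $z\in L^\times$ with
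$$x\equiv\mathrm{tr}\big(z\cdot\phi(\gamma^r)\big)\pmod{p^s}.$$

Consider the map of spectra
$$S^1\wedge\Sigma^\infty B\mu\xrightarrow{\ z\cdot\phi\ }K(L)\xrightarrow{\ \mathrm{tr}\ }K(F).$$
Its source is $1$-connected, so its composite to $\Sigma H\Z_p$ is null, and it lifts to $K(\OO)$. Composing a lift with $K(\OO)\to K(k[t])$ gives a map
$$f\colon S^1\wedge\Sigma^\infty B\mu\to K(k[t]).$$
It sends the suspension of $\gamma^r$ to $\partial_rx\in K_{2r+1}(k[t];\Z/p^s)=\WW_r(k)$.

The target of $f$ is a module over $K(\F_p)=H\Z_p$. Hence $f$ factors through $H\Z\wedge S^1\wedge B\mu$. So $\partial_r x$ is the value of a homomorphism on the Hurewicz image of $\gamma^r$ in $H_{2r}(B\mu;\Z/p^s)$. The Pontryagin ring $H_{2*}(B\mu;\Z/p^s)\cong H_{2*}(\mathbb{CP}^\infty;\Z/p^s)$ is a divided power algebra. Thus this Hurewicz image, being the $r$-th power of a class of degree two, is divisible by $r!$.

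The exponent of $\WW_r(k)$ is $p^e$, where $p^{e-1}\leq r<p^e$. If $r\geq 2p$, the exponent of $p$ in $r!$ is $\sum_{i=1}^{e-1}\lfloor r/p^i\rfloor\geq 2+(e-2)=e$. This proves the Claim.

\vskip 5pt
\noindent{\bf Claim 4:} For $p\leq r\leq 2p-1$, the map $\partial_r$ vanishes on $\ker v_r$. For $p<r\leq 2p-1$, it is zero.
\vskip 5pt

In this range $\WW_r(k)$ is the sum of $W_2(k)$, for $m=1$, and copies of $k$. By Claim 3 the image of $\partial_r$ lies in $pW_2(k)$. So this image is killed by $p$, and $\Delta$ acts on it by $\omega$.

The module $\mu_{p^2}^{\otimes p}$ is trivial over $F$. Let $\bar b$ generate $K_{2p}(\OO;\Z/p^2)\cong\Z/p^2$. We first show that $\bar b$ lifts to a class $b\in\tK_{2p}(A;\Z/p^2)$. The obstruction lies in $K_{2p}(k[t];\Z/p^2)$, which the Bockstein $\delta$ embeds in $\WW_{p-1}(k)$. There the obstruction becomes $\partial_{p-1}(\delta\bar b)$.
\begin{itemize}
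\item If $p$ is odd, $\delta\bar b$ lies in the eigenspace of $\omega^p=\omega\neq\omega^{p-1}$. So $v_{p-1}(\delta\bar b)=0$.
\item If $p=2$, the module $\mu_8^{\otimes 2}$ is trivial, so $\bar b$ is the reduction of a mod $8$ class. Then $\delta\bar b$ is divisible by $2$, and again $v_1(\delta\bar b)=0$.
\end{itemize}
In both cases the obstruction vanishes by Claim 2.

Put $j=r-p$. By \eqref{bott} and Claim 2, every element of $\ker v_r$ is congruent mod $p$ to an element $x$ whose reduction mod $p^2$ is the image of $by$, for some $y\in\tK_{2j+1}(A)$. By $(*)$, $\partial_rx\in p^2\WW_r(k)=0$. Since $\partial_r$ also kills multiples of $p$, it vanishes on $\ker v_r$.

It follows that $\Delta$ acts on the image of $\partial_r$ both by $\omega^r$ and by $\omega$. Hence $\partial_r=0$ for $p<r<2p-1$. For $r=2p-1$, let $x$ reduce to $\bar b\lambda$. Claims 1 and 2 give $v_{p-1}(\lambda)\neq 0$, so $v_r(x)\neq 0$. But $\lambda$ comes from $K_{2p-1}(A)$, so $\partial_rx=0$ by $(*)$. Thus $\partial_{2p-1}=0$.

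\vskip 5pt
\noindent{\bf Claim 5:} $\partial_p\neq 0$.
\vskip 5pt

Let $\theta=[g]\cdot\lambda\in\tK_{2p}(A)$. It lies in the $\omega$-eigenspace, and $p\theta=0$. The trivial conjugacy class of $P$ contributes a summand $\THH(W)\wedge BP$ to $\THH(A)$. As $\THH(W)$ is an $H\Z$-module,
$$\pi_{2p}(\THH(W)\wedge BP)\cong\bigoplus_i\widetilde H_i(P;\THH_{2p-i}(W)).$$
This group is killed by $p$. The trace commutes with assembly, so it sends $\theta$ to $g\otimes\bar\lambda\in H_1(P;\THH_{2p-1}(W))\cong P\otimes k$, which is non-zero. Hence $\theta$ is not divisible by $p$.

If $\partial_p$ were zero, then by \eqref{loc} the $\omega$-eigenspace of $\tK_{2p}(A)$ would be $W_2(k)$. In that group every element killed by $p$ is divisible by $p$. This proves the Claim.

\vskip 5pt

It remains to identify $Z_r$ for $r\leq p$. This group has order $p$, and $\Delta$ acts on it by $\omega^r$. The Frobenius automorphism of $W$ preserves $v_r$, so it fixes $Z_r$ pointwise. Therefore $Z_r\subset\WW_r(\F_p)$. For $r<p$ it must be the summand $m=r$ of \eqref{witt}. For $r=p$ it must be the subgroup $pW_2(\F_p)$ of the summand $m=1$. In both cases the quotient is $\WW_{r-1}(\F_p)$.
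\end{proof}

\section{The algebraic $K$-theory of groups of prime order}

We return to uncompleted $K$-theory, and indicate completion by coefficients $\Z_p$. The composite of $v_r$ with $K_{2r+1}(\Z[\zeta],\pi)\to K_{2r+1}(F;\Z_p)$ is again denoted $v_r$.

\begin{lemma}\label{global}
For $1\leq r\leq p$, the map $v_r$ is non-zero on $K_{2r+1}(\Z[\zeta],\pi)$.
\end{lemma}

\begin{proof}
Let $R=\Z[\zeta,1/p]$. For $n\geq 2$ we have $K_n(\Z[\zeta],\pi)\otimes\Z_p=K_n(R)\otimes\Z_p$, so we may work with the latter groups.

Suppose that $p$ is odd. By \cite[VI.8.2]{W13},
$$K_{2r}(R)/p\cong H^2_{et}(R,\mu_p^{\otimes(r+1)})=H^2_{et}(R,\mu_p)\otimes\mu_p^{\otimes r}.$$
The $\omega^r$-eigenspace of this group is isomorphic to $H^2_{et}(\Z[1/p],\mu_p)$. It vanishes, because the Picard and Brauer groups of $\Z[1/p]$ have no $p$-part. So the $\omega^r$-eigenspace of the finite group $K_{2r}(R)\otimes\Z_p$ is zero.

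Start from $x_0=[p]\in K_1(R)$. By the previous paragraph, we can inductively lift $\beta x_{r-1}$ to a class $x_r$ in the $\omega^r$-eigenspace of $K_{2r+1}(R)\otimes\Z_p$. Since $v_0(x_0)=p-1\neq 0$, we have $v_r(x_r)\neq 0$ for all $r$.

Suppose that $p=2$. We saw in Section 3 that $v_1(\lambda)\neq 0$. The group $K_4(\Z)$ has no $2$-torsion \cite{RW}. So $\beta\lambda$ lifts to $K_5(\Z)$, and $v_2$ is non-zero on the lift.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The sequence \eqref{five} maps to the sequence \eqref{loc}. The map $\WW_r(\F_p)\to\WW_r(k)$ is split injective, because $\Z/p^s$ is a summand of $W_s(k)$.

By Proposition \ref{key} and Lemma \ref{global}, the map $\partial_r$ in \eqref{five} is zero for $r>p$. For $r\leq p$ it has kernel $\ker v_r$ and image $Z_r$. This proves (2).

Put $Z_r=0$ for $r>p$. Then \eqref{five} gives an exact sequence
$$0\to\WW_r(\F_p)/Z_r\to\tK_{2r}(\Z P)\to K_{2r}(\Z[\zeta],\pi)\to 0,$$
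whose first term is $\WW_{r_p}(\F_p)$. The composite
$$\WW_r(\F_p)/Z_r\to\tK_{2r}(\Z P)\to\tK_{2r}(A;\Z_p)=\WW_r(k)/Z_r$$
is split injective. So the sequence splits, which proves (1).
\end{proof}

By averaging the retraction, we may take this splitting to be $\Delta$-equivariant.

\section{The algebraic $K$-theory of groups of square-free order}

Let $\Kn(R)$ be the fiber of $K(R)\to KH(R)$. We need the following results of Weibel \cite{W81}, \cite{W89}.
\begin{itemize}
\item $\Kn$ vanishes on regular rings, and $KH$ sends Milnor squares to homotopy pullbacks.
\item $\Kn(R)[1/q]\simeq\Kn(R[1/q])$ for $R$ flat over $\Z$ and $q$ prime.
\end{itemize}
Both $K$ and $KH$ satisfy Mayer--Vietoris for arithmetic squares. So for $G$ finite, $\Kn(\Z G)$ is the sum of the spectra $\Kn(\Z_qG)$ over the primes $q$ dividing $|G|$. The homotopy groups of the $q$-th summand are $q$-power torsion.

\begin{proposition}\label{nil}
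Suppose that $G$ has a Sylow subgroup $P$ of order $p$, with normalizer $N$ and centralizer $B=P\times C$. Then restriction is an isomorphism
$$\Kn_n(\Z_pG)\cong\Kn_n(\Z_pB)^{N/B}.$$
This group is zero for $n$ odd, and is isomorphic to $\WW_r(G,p)$ for $n=2r\geq 2$.
\end{proposition}

\begin{proof}
For $H\leq G$ write $M(H)=\Kn_n(\Z_pH)$. This is a $p$-local Mackey functor, and it vanishes when $p\nmid|H|$. Tensoring with lattices makes it a Frobenius module over $G_0(\Z_{(p)}H)=G_0(\Q H)$. By hyperelementary induction \cite{Dr}, $M(G)$ is therefore generated by induction from subgroups $H=E\rtimes P$, with $E$ cyclic of order prime to $p$.

For such an $H$, write $E=E'\times E''$ with $E'=E^P$ and $E''=[E,P]$. Then $P$ permutes the non-trivial characters of $E''$ freely. So $\Z_pH$ is the product of $\Z_p[H/E'']$ and the crossed product of an \'etale $\Z_p$-algebra by a free action of $P$. The second factor is regular. Hence $M(H)=M(H/E'')$, and $M(H)$ is generated by induction from $E'\times P\leq B$.

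We conclude that induction $M(B)_{N/B}\to M(G)$ is onto. If $x\notin N$, then $B\cap xBx^{-1}$ has order prime to $p$. So by the double coset formula, the composite
$$M(B)_{N/B}\to M(G)\to M(B)^{N/B}$$
is the norm. This is an isomorphism, since $N/B\leq\Delta$ has order prime to $p$. The first assertion follows.

The rings $\Z_pC$, $\Z_p[\zeta]C$ and $\F_pC$ are regular. So for $R=\Z_pC$, the middle term of \eqref{fib2} is the reduced part of $KH(RP)$. Thus $M(B)=K_{n+1}(\F_pC[t],t)$.

The ring $\F_pC$ is Morita equivalent to its center $\mathfrak z$, a product of finite fields. The equivalence is given by the sum of the simple modules, so it commutes up to isomorphism with automorphisms and with extension of scalars. By Theorem \ref{BM}, $M(B)=0$ for $n$ odd. For $n=2r$ we get
$$M(B)=\WW_r(\mathfrak z)=\WW_r(\F_p)\otimes W(\mathfrak z),$$
where $N$ acts on the first factor through $\Delta$.

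Now $W(\mathfrak z)$ is the center of $\Z_pC$, which is the permutation module on the conjugacy classes of $C$. The stabilizer of the class of $c$ has image of order $e=e(c)$ in $\Delta$. Its invariants in $\WW_r(\F_p)$ are the summands of \eqref{witt} with $e\mid m$. These add up to $\WW_{\lfloor r/e\rfloor}(\F_p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The exact sequence follows from Proposition \ref{nil}. The ring $WC$ is a product of matrix rings over $W$, one for each irreducible character $\chi$ of $C$. So $WB$ is Morita equivalent to $\prod_\chi A$. Restriction to $B$ followed by extension of scalars gives maps $\rho=(\rho_\chi)$ from the invariants of $\Z G$ to those of $\prod_\chi A$. On the $p$-part of $\Kn_{2r}$, the map $\rho$ is the composite
$$\WW_r(G,p)=\WW_r(\mathfrak z)^{N/B}\subset\WW_r(\mathfrak z)\to\WW_r(\mathfrak z\otimes k)=\prod_\chi\WW_r(k).$$
This is split injective.

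If $r>p$, then $\Kn_{2r}(A)=\WW_r(k)\to\tK_{2r}(A;\Z_p)$ is an isomorphism, by \eqref{loc} and Proposition \ref{key}. So the composite
$$\WW_r(G,p)\xrightarrow{\ \iota\ }K_{2r}(\Z G)\xrightarrow{\ \rho\ }\prod_\chi\tK_{2r}(A;\Z_p)$$
is split injective, and hence so is $\iota$. For $|G|$ square-free, add the resulting retractions over all primes dividing $|G|$.
\end{proof}

The proof also determines $K_{2r+1}(\Z G)_{(p)}=\ker\partial$ when $r\leq p$. For $x\in KH_{2r+1}(\Z G)$, let $x_\chi$ and $x'_\chi$ be the images of $\rho_\chi(x)$ under the maps $A\to\OO$ given by $g\mapsto\zeta$ and $g\mapsto 1$. Since $\rho$ is injective on $\WW_r(G,p)$, Proposition \ref{key} shows that $\partial x=0$ if and only if $v_r(x_\chi)=v_r(x'_\chi)$ for all $\chi$.

\section{Reflection groups and final computations}

Let $\Gamma$ be as in Theorem \ref{C}. A finite Coxeter group of rank at least three has two commuting generators. So the finite special subgroups of $\Gamma$ are the trivial group, a copy of $C_2$ for each vertex of $\mathcal G$, and a dihedral group $D_{m_e}$ of order $2m_e$ for each edge.

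\subsection{The dihedral groups}

\begin{lemma}\label{dih}
For $q$ an odd prime and $n\geq 2$, the kernel of the split surjection $K_n(\Z D_q)\to K_n(\Z C_2)$ is isomorphic to $Y_n(q)$.
\end{lemma}

\begin{proof}
Both groups are finitely generated \cite{Ku}. So it suffices to compare them after inverting $q$ and after localizing at $q$.

Let $\Lambda$ be the crossed product $\Z[\zeta_q]\rtimes C_2$. Its action on $\Z[\zeta_q]$ identifies it with the order of matrices in $M_2(R_q)$ that are triangular mod $\mathfrak q$. Writing $T_2$ for triangular matrices, we have Milnor squares
$$\xymatrix{\Z D_q\ar[r]\ar[d]&\Lambda\ar[d] & \Lambda\ar[r]\ar[d]&M_2(R_q)\ar[d]\\
\Z C_2\ar[r]&\F_qC_2 & T_2(\F_q)\ar[r]&M_2(\F_q).}$$
Here $\F_qC_2$ is the diagonal quotient of $T_2(\F_q)$, and the two rings have the same $K$-theory. By the facts recalled in Section 5, both squares give homotopy pullbacks on $K[1/q]$. So after inverting $q$, our kernel is $K_n(R_q,\mathfrak q)$.

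The $q$-hyperelementary subgroups of $D_q$ are $1$, $C_2$ and $C_q$. So by Dress induction \cite{Dr}, \cite{Ku}, our kernel localized at $q$ is the subgroup of $\tK_n(\Z C_q)_{(q)}$ fixed by $-1\in\Delta$. For $n=2r$, the equivariant splitting of Theorem \ref{A} identifies it with $Y_n(q)_{(q)}$.

For $n=2r+1$, Theorem \ref{A} identifies it with a subgroup of finite index in $K_n(R_q)_{(q)}$. The $q$-torsion of $K_n(\Z[\zeta_q])$ is $H^0(\Q(\zeta_q),\Q_q/\Z_q(r+1))$. It lies in the $\omega^{r+1}$-eigenspace, so $v_r$ kills it. Our subgroup thus contains all the torsion, and is abstractly isomorphic to $K_n(R_q)_{(q)}$.
\end{proof}

\subsection{The Nil-groups}

The only Nil-groups that we need follow directly from \cite{LT23} and a theorem of Hesselholt.

\begin{lemma}\label{NK}
For $n\geq 2$, the group $NK_n(\Z C_2)$ is a countably infinite sum of copies of $\bigoplus_{2\leq 2^j\leq n}\Z/2^j$.
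\end{lemma}

\begin{proof}
By \eqref{fib2} for $R=\Z[u]$, the group $NK_n(\Z C_2)$ is the cokernel of the split injection $K_{n+1}(\F_2[t],t)\to K_{n+1}(\F_2[u][t],t)$. For a regular $\F_2$-algebra $S$ we have
$$K_{n+1}(S[t],t)\cong K_n\big(S[x,y]/(xy),(x,y)\big)\cong\bigoplus_{m\geq 1}\WW_m\Omega_S^{n-2m}.$$
The first isomorphism comes from the pullback square for the coordinate axes in \cite[Introduction]{LT23}. The second is the main theorem of \cite{He}.

So we obtain $\WW_r(\F_2[u])/\WW_r(\F_2)$ for $n=2r$, and $\WW_r\Omega^1_{\F_2[u]}$ for $n=2r+1$. These groups decompose as in \eqref{witt}. By \cite[I.2]{Il}, both $W_s(\F_2[u])/W_s(\F_2)$ and $W_s\Omega^1_{\F_2[u]}$ are sums of cyclic groups. There is one summand $\Z/2^{s-i}$ for each positive element of $\Z[1/2]$ with denominator $2^i$, where $0\leq i<s$. The largest $s$ that occurs is $s(1,r)$, which is the largest $j$ with $2^j\leq n$.
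\end{proof}

\subsection{Proof of Theorem \ref{C}}

The group $\Gamma$ acts properly and cocompactly on its Davis complex $\Sigma$, which is CAT(0) and is a model for $E_{\mathcal{FIN}}(\Gamma)$ \cite{Da}. By \cite{Weg}, the Farrell--Jones conjecture holds in all degrees for $\Gamma$ and its subgroups. Together with the splitting theorem of Bartels \cite{Ba}, this gives
$$K_n(\Z\Gamma)\cong H_n^\Gamma(\Sigma;K)\oplus H_n^\Gamma(\Sigma\to *;K).$$

\vskip 5pt
\noindent{\bf The first summand.} It is $\pi_n$ of the homotopy colimit of $K(\Z H)$ over the poset of finite special subgroups $H$. The augmentation splits off $K(\Z)$. What remains is the homotopy colimit of $\tK(\Z H)$ over the poset of vertices and edges of $\mathcal G$.

The sign character maps this diagram to the constant diagram $\tK(\Z C_2)$. This map of diagrams splits. Indeed, the poset has no chains of length two, so a map in the other direction needs only a map at each object and a homotopy for each arrow. These exist because the two generators of $D_{m_e}$ are conjugate, and the composite with the sign map is an equivalence at each object.

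The constant diagram has homotopy colimit $\tK(\Z C_2)\wedge\mathcal G_+$. It contributes $\tK_n(\Z C_2)^{b_0}\oplus\tK_{n-1}(\Z C_2)^{b_1}$. The complementary diagram vanishes on the vertices. By Lemma \ref{dih} it contributes $\bigoplus_eY_n(m_e)$.

\vskip 5pt
\noindent{\bf The second summand.} Conjugacy classes of reflections correspond to components of $\mathcal G$. No two distinct reflections commute, as $\Gamma$ has no subgroup of order $4$. So by Brink's theorem \cite{Br}, the centralizer of a reflection $s$ is $C_\Gamma(s)=\langle s\rangle\times F_s$, where $F_s$ is the fundamental group of the corresponding component. In particular $F_s$ is free, and $s$ is the only involution in $C_\Gamma(s)$.

Let $\mathcal F$ be the family of subgroups of $\Gamma$ that are finite, free or infinite dihedral. Let $\widetilde{\mathcal F}$ consist of $\mathcal F$ and all subgroups of the groups $C_\Gamma(s)$.

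We check that $\widetilde{\mathcal F}$ contains every infinite virtually cyclic subgroup $V$. The fixed set in $\Sigma$ of a subgroup of odd prime order is convex and consists of centers of $2$-cells. It is thus a single point, so such a subgroup has finite normalizer. Hence the maximal finite normal subgroup of $V$ is either trivial or generated by a reflection $s$. In the first case $V$ is $\Z$ or $D_\infty$, and in the second $V\leq C_\Gamma(s)$.

For free groups and for $D_\infty$, assembly from finite subgroups is an isomorphism \cite{Wa}. By the transitivity principle \cite{LR}, the second summand is therefore the relative homology of $E_{\mathcal F}(\Gamma)\to E_{\widetilde{\mathcal F}}(\Gamma)$.

The collection of groups $C_\Gamma(s)$ is closed under conjugation, and each of them is self-normalizing. Two distinct ones intersect in a free group. Every member of $\widetilde{\mathcal F}\setminus\mathcal F$ lies in one of them. So the collection is adapted to $(\mathcal F,\widetilde{\mathcal F})$ in the sense of Lafont--Ortiz, and the pushout of \cite[Proposition 3.1]{LO} gives
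$$H_n^\Gamma(\Sigma\to *;K)\cong\bigoplus_{(s)}H_n^{C_\Gamma(s)}\big(E_{\mathcal{FIN}}(C_\Gamma(s))\to *;K\big),$$
where the sum is over conjugacy classes of reflections.

The group $C_2\times F_s$ is hyperbolic, and its maximal infinite virtually cyclic subgroups are copies of $C_2\times\Z$. By \cite[Section 3]{LO} and the Bass--Heller--Swan formula, each conjugacy class of these contributes $NK_n(\Z C_2)^2$. There are no such classes if $b_1=0$. Otherwise there is at least one, and there are at most countably many. By Lemma \ref{NK}, the second summand is $\mathcal N_n$. \qed

\section{Appendix: two examples}

\subsection{The group of order two}

The $2$-primary $K$-groups of $\Z$ are known in all degrees \cite{RW}. So Theorem \ref{A} gives all the groups $K_n(\Z C_2)$ modulo odd torsion. The first few are as follows.

\renewcommand{\arraystretch}{1.4}
$$\begin{array}{|c|c||c|c|}
\hline n & K_n(\Z C_2) & n & K_n(\Z C_2)\\ \hline\hline
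2 & (\Z/2)^2 & 7 & (\Z/16)^2\\ \hline
3 & \Z/16\oplus\Z/8 & 8 & \Z/8\oplus\Z/2\\ \hline
4 & \Z/2 & 9 & \Z^2\oplus(\Z/2)^2\\ \hline
5 & \Z^2 & 10 & \Z/8\oplus(\Z/2)^4\\ \hline
6 & \Z/4\oplus\Z/2 & 11 & (\Z/16)^2\\ \hline
\end{array}$$
\centerline{\bf Table 1: The groups $K_n(\Z C_2)$ modulo odd torsion.}

\subsection{The regular ideal tetrahedron}

All six dihedral angles of this tetrahedron are $60^\circ$. So $b_0=1$ and $b_1=3$, and for $n\geq 2$,
$$K_n(\Z\Gamma)\cong K_n(\Z)\oplus\tK_n(\Z C_2)\oplus\tK_{n-1}(\Z C_2)^3\oplus Y_n(3)^6\oplus\bigoplus_\infty\ \bigoplus_{2\leq 2^j\leq n}\Z/2^j.$$
For $n=2,3,5,6,7$, the groups $K_n(\Z)$ are $\Z/2$, $\Z/48$, $\Z$, $0$, $\Z/240$. By the $e$-invariant, the maps to $K_n(\F_2)$ and $K_n(\F_3)$ are onto for $n=3,7$; see \cite[Chapter VI]{W13}. Also $\tK_1(\Z C_2)=\Z/2$ and $\tK_5(\Z C_2)\cong\Z$. This gives the following integral values.

$$\begin{array}{|c|c|c|c|}
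\hline n & \tK_n(\Z C_2) & Y_n(3) & K_n(\Z\Gamma)\\ \hline\hline
2 & \Z/2 & \Z/2 & \bigoplus_\infty\Z/2\\ \hline
3 & \Z/8 & \Z/6 & \Z/48\oplus\Z/8\oplus(\Z/3)^6\oplus\bigoplus_\infty\Z/2\\ \hline
6 & \Z/4\oplus\Z/2 & \Z/3 & \Z^3\oplus(\Z/3)^6\oplus\bigoplus_\infty(\Z/2\oplus\Z/4)\\ \hline
7 & \Z/16 & \Z/3 & \Z/240\oplus\Z/16\oplus(\Z/3)^6\oplus\bigoplus_\infty(\Z/2\oplus\Z/4)\\ \hline
\end{array}$$
\centerline{\bf Table 2: The reflection group of the regular ideal tetrahedron.}

\end{document}
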